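\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Id}{I}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\vol}{vol}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\title{Sharp inequalities for the surface area and the top intrinsic volumes in L\"owner position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among convex bodies in $\R^n$ whose L\"owner ellipsoid is the unit ball, the regular simplex has the least volume (Barthe) and the least mean width (Schmuckenschl\"ager). We show that it also has the least surface area once $n$ exceeds an absolute constant. More generally, it is the unique minimizer of the intrinsic volume $V_{n-k}$ for all $k$ up to order $n/\log n$, with a dimension-free stability estimate. Among origin symmetric bodies of large dimension, the surface area is minimized by the cross-polytope. In every dimension, the surface area of the simplex is within a factor $2$ of the minimum.
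\end{abstract}

\section{Introduction}

Many extremal problems for convex bodies become meaningful only after an affine position has been fixed, and their solution is then typically a simplex. A convex body $K\subset\R^n$, $n\ge2$, is in \emph{John position} if the Euclidean unit ball $B^n$ is its largest inscribed ellipsoid, and in \emph{L\"owner position} if $B^n$ is its smallest circumscribed ellipsoid. We measure $K$ by its intrinsic volumes $V_j(K)$, which are defined by Steiner's formula
$$
V(K+rB^n)=\sum_{j=0}^n\kappa_{n-j}V_j(K)\,r^{n-j},\qquad r\ge0 .
$$
Here $V=V_n$ is the volume and $\kappa_d$ is the volume of $B^d$. The surface area is $S=2V_{n-1}$, and $V_1$ is proportional to the mean width. We write $\Delta_n$ for a regular simplex with vertices on $S^{n-1}$, and $\Delta_n^\circ$ for its polar.

\begin{theo}[Ball, Barthe, Schmuckenschl\"ager]\label{known}
Let $K\subset\R^n$ be a convex body.
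\begin{enumerate}
\item[{\rm (i)}] If $K$ is in John position, then $V_j(K)\le V_j(\Delta_n^\circ)$ for $j=1,n-1,n$.
\item[{\rm (ii)}] If $K$ is in L\"owner position, then $V_j(K)\ge V_j(\Delta_n)$ for $j=1,n$.
\end{enumerate}
\end{theo}

In (i), the cases $j=n-1,n$ are due to Ball \cite{Bal91} and the case $j=1$ to Barthe \cite{Bar98b}. In (ii), the volume was treated by Barthe \cite{Bar98} and the mean width by Schmuckenschl\"ager \cite{Sch99}. Versions for isotropic measures are given by Lutwak, Yang, Zhang \cite{LYZ07} and Li, Leng \cite{LiL12}, and stability versions by B\"or\"oczky, Hug \cite{BoH17} and B\"or\"oczky, Fodor, Hug \cite{BFH}. For the other intrinsic volumes, we mention the results of Hug, Schneider \cite{HS11} on zonoids. Their sum, the Wills functional, was bounded for symmetric bodies in John position by Alonso-Guti\'errez, Hern\'andez Cifre, Yepes Nicol\'as \cite{AHY}.

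The surface area is missing from (ii). In John position it is controlled by the volume, because $S(K)\le nV(K)$. In L\"owner position the corresponding inequality is $S(K)\le n^2V(K)$, which points the wrong way. Combining (ii) with the isoperimetric inequality gives a lower bound of order only $S(\Delta_n)/\sqrt n$. To our knowledge, the minimum of $V_j$ in L\"owner position was not known for any $1<j<n$. Our first result determines it for the surface area in high dimensions.

\begin{theo}\label{surface}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$ and every convex body $K\subset\R^n$ in L\"owner position.
\begin{enumerate}
\item[{\rm (i)}] $S(K)\ge S(\Delta_n)$, with equality only for regular simplices.
\item[{\rm (ii)}] If $K=-K$, then $S(K)\ge 2^n\sqrt n/(n-1)!$, with equality exactly for regular cross-polytopes.
\end{enumerate}
\end{theo}

Part (i) is a special case of a stronger statement. By John's theorem \cite{Joh48,Bal92}, a body $K$ in L\"owner position has contact points $v_1,\dots,v_N\in K\cap S^{n-1}$ and weights $b_i>0$ with
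\begin{equation}\label{john}
\sum_i b_i\,v_i\otimes v_i=\Id_n,\qquad \sum_i b_iv_i=o .
\end{equation}
In other words, they form a centered isotropic measure.

\begin{theo}\label{main}
There is an absolute constant $\gamma>0$ with the following property. Let $1\le k\le\gamma n/\log n$, and let the convex body $K\subset\R^n$ contain unit vectors $v_i$ satisfying \eqref{john}. Then there is a regular simplex, with vertex set $X\subset S^{n-1}$, such that
$$
V_{n-k}(K)\ge \exp\Big(\gamma\sum_i b_i\dist(v_i,X)^2\Big)\,V_{n-k}(\Delta_n).
$$
In particular, regular simplices are the only minimizers of $V_{n-k}$ in L\"owner position.
\end{theo}

We have not computed $n_0$ or $\gamma$. Our argument leaves open the exact minimum of the surface area for $3\le n<n_0$, and that of $V_j$ for $1<j<n-\gamma n/\log n$. The following weaker bound needs no restriction on the dimension.

\begin{theo}\label{half}
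If $K\subset\R^n$ is in L\"owner position, then $S(K)>\frac12S(\Delta_n)$.
\end{theo}

Our starting point is the method of B\"or\"oczky, Fodor, Hug \cite{BFH}. They lift the contact points to $\R^{n+1}$, as Ball did, and follow Barthe's transportation proof of the reverse Brascamp--Lieb inequality. As the transportation map has non-constant derivative, a stable form of the Ball--Barthe determinant inequality produces a gain unless the contact points are close to a regular simplex.

In \cite{BFH} this gain strengthens a known inequality, whereas we spend it to obtain a new one. We carry out the transportation separately on each face of codimension $k$ of an auxiliary regular simplex (Section~\ref{secfaces}). The passage to a face causes a loss. If $\theta$ measures the distance of the contact points from a regular simplex, then the average loss is of order $\theta k\log n/n$, while the gain is of order $\theta$ (Section~\ref{secmain}). For this comparison the stability estimates have to be dimension-free, and we prove them in Sections~\ref{secBB} and~\ref{secbasis}. Very small values of $\theta$ are treated by a first variation in Section~\ref{seclocal}. The recent stability theorems for Brascamp--Lieb inequalities in \cite{Amm26,BeC26} concern a different question, the closeness of the functions to extremizers.

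\section{Isotropic measures and the transportation map}\label{secsetup}

The letter $C$ stands for positive absolute constants, which may change from line to line. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. For mixed volumes and area measures we refer to Schneider \cite{Sch14}.

Put $m=n+1$ and view $\R^n$ as $e^\perp\subset\R^m$ for a unit vector $e$. Given \eqref{john}, let
$$
u_i=\sqrt{\tfrac nm}\,v_i+\tfrac1{\sqrt m}\,e,\qquad c_i=\tfrac mn\,b_i,\qquad \one=\sqrt m\,e,\qquad W=\one^\perp .
$$
The $u_i$ are unit vectors, and
\begin{equation}\label{iso}
\sum_ic_i\,u_i\otimes u_i=\Id_m,\qquad \langle u_i,\one\rangle=1,\qquad \sum_ic_iu_i=\one,\qquad\sum_ic_i=m .
\end{equation}
Let $Q=\conv\{u_1,\dots,u_N\}$. For an orthonormal basis with $e_1+\dots+e_m=\one$, let $\Sigma=\conv\{e_1,\dots,e_m\}$. The lifting is a similarity, so
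\begin{equation}\label{lift}
V_j(K)/V_j(\Delta_n)\ge V_j(Q)/V_j(\Sigma).
\end{equation}
For a set $A$ of indices we write $c(A)=\sum_{i\in A}c_i$. The \emph{defect} of the system is
$$
\theta=\sum_{i,l}c_ic_l\,\rho_{il}^2(1-\rho_{il}),\qquad\text{where }\rho_{il}=\langle u_i,u_l\rangle .
$$

Let $g$ be the standard Gaussian density on $\R$. The map $T(y)=-\log\int_y^\infty g$ transports it to the exponential density, so that
\begin{equation}\label{transport}
T'e^{-T}=g,\qquad \int_\R Tg=1 .
\end{equation}
A standard Gaussian variable conditioned to exceed $y$ has mean $T'(y)$ and variance $1-T''(y)$. As $T''=T'(T'-y)$, it follows that $0<T''<1$. We also have
\begin{equation}\label{Tbounds}
T(y)+|\log T'(y)|\le C(1+y^2)\ \text{ for }y\in\R,\qquad T(y)\le2e^{-y^2/2}\ \text{ for }y\le0 .
\end{equation}

Put $\xi(t)=t/(1+t)$ and $\Xi=\xi\circ T'$. Then $\Xi:\R\to(0,1)$ is strictly increasing and $1$-Lipschitz. Hence the first normalized Hermite coefficient $h_1$ of $\Xi$ and the second one $h_2$ of $\Xi(|\cdot|)$ are positive. For jointly Gaussian standard variables $X,X'$ with correlation $\rho$, the Hermite expansion gives
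\begin{equation}\label{hermite}
\E\big(\Xi(X)-\Xi(X')\big)^2\ge2h_1^2(1-\rho),\qquad
\E\big(\Xi(|X|)-\Xi(|X'|)\big)^2\ge2h_2^2(1-\rho^2).
\end{equation}

\section{A dimension-free form of the Ball--Barthe inequality}\label{secBB}

Without its last term, the next lemma is the Ball--Barthe inequality (see \cite{Bar98}). It takes the place of the stability version from \cite{BoH17} that is used in \cite{BFH}.

\begin{lemma}\label{BB}
If $x_i\in\R^d$ satisfy $\sum_ix_i\otimes x_i=\Id_d$, and $t_i>0$, then
$$
\log\det\Big(\sum_it_i\,x_i\otimes x_i\Big)\ge\sum_i\|x_i\|^2\log t_i+\frac14\sum_{i,l}\langle x_i,x_l\rangle^2\big(\xi(t_i)-\xi(t_l)\big)^2 .
$$
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_d$ be orthonormal eigenvectors of $\sum_it_i\,x_i\otimes x_i$ with eigenvalues $s_r$, and put $p_{ir}=\langle x_i,y_r\rangle^2$. Then $\sum_ip_{ir}=1$, $\sum_ip_{ir}t_i=s_r$ and $\sum_rp_{ir}=\|x_i\|^2$. By Taylor's formula,
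$$
\frac ts-1-\log\frac ts\ge\frac{(t-s)^2}{2\max\{t,s\}^2}\ge\frac12\big(\xi(t)-\xi(s)\big)^2\qquad\text{for }s,t>0 .
$$
With $\xi_i=\xi(t_i)$ we obtain
$$
\sum_r\log s_r-\sum_i\|x_i\|^2\log t_i=\sum_{i,r}p_{ir}\Big(\frac{t_i}{s_r}-1-\log\frac{t_i}{s_r}\Big)\ge\frac12\sum_{i,r}p_{ir}\big(\xi_i-\xi(s_r)\big)^2 .
$$
Let $B=\sum_i\xi_i\,x_i\otimes x_i$. For fixed $r$, the last sum over $i$ is at least the variance $\sum_ip_{ir}\xi_i^2-\langle By_r,y_r\rangle^2$. These variances add up to at least
$$
\sum_i\|x_i\|^2\xi_i^2-\tr B^2=\frac12\sum_{i,l}\langle x_i,x_l\rangle^2(\xi_i-\xi_l)^2 ,
$$
as required.
\end{proof}

The remainder term is robust under perturbation of the vectors.

\begin{lemma}\label{robust}
Let $u_i,\hat w_i$, $i\in\cA$, be vectors such that $\sum_\cA c_i\,u_i\otimes u_i$ and $\sum_\cA c_i\,\hat w_i\otimes\hat w_i$ are at most the identity, and let $\xi_i,\xi_i'\in[0,1]$. Then
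\begin{align*}
\sum_{i,l\in\cA}c_ic_l\langle\hat w_i,\hat w_l\rangle^2(\xi_i-\xi_l)^2\ge{}&\frac12\sum_{i,l\in\cA}c_ic_l\langle u_i,u_l\rangle^2(\xi'_i-\xi'_l)^2\\
&-8\sum_{i\in\cA}c_i\big(\|\hat w_i-u_i\|^2+(\xi_i-\xi_i')^2\big).
\end{align*}
\end{lemma}

\begin{proof}
The numbers $x=\langle\hat w_i,\hat w_l\rangle(\xi_i-\xi_l)$ and $y=\langle u_i,u_l\rangle(\xi'_i-\xi'_l)$ satisfy
$$
|x-y|\le|\langle\hat w_i-u_i,\hat w_l\rangle|+|\langle u_i,\hat w_l-u_l\rangle|+|\langle u_i,u_l\rangle|\big(|\xi_i-\xi_i'|+|\xi_l-\xi_l'|\big).
$$
Now use $x^2\ge\frac12y^2-(x-y)^2$ and sum over $i$ and $l$.
\end{proof}

\section{The defect and approximation by an orthonormal basis}\label{secbasis}

\begin{lemma}\label{basis}
Given \eqref{iso}, there are an orthonormal basis $e_1,\dots,e_m$ with sum $\one$ and a map $i\mapsto a(i)\in\{1,\dots,m\}$ such that
$$
\varepsilon:=\sum_ic_i\|u_i-e_{a(i)}\|^2\le C\theta .
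$$
\end{lemma}

\begin{proof}
Let $\theta_i=\sum_lc_l\rho_{il}^2(1-\rho_{il})$, and call $i$ \emph{good} if $\theta_i\le10^{-4}$. The other indices, called bad, have total weight at most $10^4\theta$. Let $N_i=\{l:\|u_l-u_i\|\le\frac1{10}\}$. Since $\sum_lc_l\rho_{il}^2=1$, we have
\begin{equation}\label{Ni}
c(N_i)\ge1-200\,\theta_i .
\end{equation}
Suppose that $i,i'$ are good and $\frac15<\|u_i-u_{i'}\|<1$. Then $0.39<\rho_{il}<0.995$ for $l\in N_{i'}$, so $\theta_i>0.98\cdot0.39^2/200>10^{-4}$, which is absurd. Thus the good indices split into classes of diameter at most $\frac15$, at mutual distances at least $1$. Each class has weight at most $2$.

For a class $A$, let $\theta_A=\sum_{i\in A}c_i\theta_i$, and let $\beta_A$ be the weight of the bad indices in $\bigcup_{i\in A}N_i$. Then $\sum_A(\theta_A+\beta_A)\le C\theta$. If $c(A)<\frac12$, then \eqref{Ni} gives $\beta_A\ge0.48$, so such classes have total weight at most $C\theta$. If $c(A)\ge\frac12$, then \eqref{Ni} gives $c(A)\ge1-\beta_A-400\,\theta_A$, so there are at most $m+C\theta$ such classes. We can therefore select classes $A_1,\dots,A_d$, $d\le m$, each of weight at least $\frac12$, with total weight at least $m-C\theta$.

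Put $y_a=c(A_a)^{-1/2}\sum_{i\in A_a}c_iu_i$ for $a\le d$, and $y_a=o$ for $d<a\le m$. For $a\le d$,
$$
0\le c(A_a)-\|y_a\|^2=\frac1{c(A_a)}\sum_{i,l\in A_a}c_ic_l(1-\rho_{il})\le3\theta_{A_a}.
$$
The Cauchy--Schwarz inequality and \eqref{iso} give $\sum_a\langle y_a,x\rangle^2\le\|x\|^2$. Hence the matrix with columns $y_a$ has singular values $s_a\le1$ with $\sum_as_a^2\ge m-C\theta$. Its polar decomposition provides an orthonormal basis with
$$
\sum_a\|y_a-e_a\|^2=\sum_a(1-s_a)^2\le C\theta .
$$
For $a\le d$, the unit vector $\hat y_a=y_a/\|y_a\|$ satisfies $\|\hat y_a-e_a\|\le2\|y_a-e_a\|$ and
$$
\sum_{i\in A_a}c_i\|u_i-\hat y_a\|^2=2c(A_a)-2c(A_a)^{1/2}\|y_a\|\le6\theta_{A_a}.
$$
Setting $a(i)=a$ on $A_a$, and choosing $a(i)$ arbitrarily elsewhere, we get $\varepsilon\le C\theta$.

It remains to adjust $s=\sum_ae_a$. By \eqref{iso},
$\|s-\one\|^2=\sum_ic_i\langle s,u_i-e_{a(i)}\rangle^2\le m\varepsilon$.
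A rotation $U$ in a two-dimensional plane with $Us=\one$ thus satisfies
$$
\sum_ic_i\|U^{-1}u_i-u_i\|^2=\|U-\Id_m\|_{HS}^2=\tfrac2m\|s-\one\|^2\le2\varepsilon .
$$
Replacing $e_a$ by $Ue_a$ multiplies $\varepsilon$ by at most $6$.
\end{proof}

We fix this basis until the end of Section~\ref{seclocal}, and write
$$
\delta_i=u_i-e_{a(i)}\in W,\qquad d_i=\|\delta_i\|^2,\qquad j=n-k,\qquad f=m-k=j+1 .
$$

\section{Intrinsic volumes and transportation on faces}\label{secfaces}

For a face $F$ of an $n$-polytope $D$, let $N(F)$ be its normal cone and $\alpha(F)$ its external angle, and let $\pi_F$ be the orthogonal projection onto the linear subspace parallel to $F$. Recall that $V_j(D)=\sum_{\dim F=j}\alpha(F)\vol_j(F)$. The next lemma rests on the well-known description of mixed volumes by Monge--Amp\`ere masses, as in Alesker, Dar, Milman \cite{ADM}.

\begin{lemma}\label{faces}
Let $\Phi$ be a $C^2$ function on $\R^n$ with positive definite Hessian, whose gradient takes values in a convex body $K$. For every $n$-polytope $D$,
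$$
V_j(K)\ge\sum_{\dim F=j}\alpha(F)\,\vol_j\big(\pi_F\nabla\Phi(\relint F)\big).
$$
\end{lemma}

\begin{proof}
Let $K_0\subset K$ be the closure of the domain of the Legendre transform of $\Phi$, and let $\chi=\dist(\cdot,D)$. For $r>0$, the domain of the Legendre transform of $\Phi+r\chi$ has closure $K_0+rB^n$. The Monge--Amp\`ere measure of $\Phi+r\chi$, which assigns to a Borel set the volume of its subdifferential image (see \cite{Fig17}), therefore has total mass $V(K_0+rB^n)$.

Outside $D$ the function $\chi$ is locally $C^{1,1}$. So the mass of $\R^n\setminus D$ is the integral of $\det(\nabla^2\Phi+r\nabla^2\chi)$, a polynomial in $r$ with non-negative coefficients. On the relative interior of a face $F$ of dimension $d\le n$, the subdifferential of $\chi$ is $N(F)\cap B^n$, and $\pi_F\nabla\Phi$ is injective. By Fubini's theorem, the mass of $\relint F$ is
$$
r^{n-d}\kappa_{n-d}\,\alpha(F)\vol_d\big(\pi_F\nabla\Phi(\relint F)\big).
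$$
We compare the coefficients of $r^{n-j}$ with Steiner's formula, and use $V_j(K_0)\le V_j(K)$.
\end{proof}

Now let $J$ be a uniformly random $k$-element subset of $\{1,\dots,m\}$, and let $F$ be its complement. We write $P_J,P_F$ for the coordinate projections, $\R^F$ for the range of $P_F$, and $\one_J=P_J\one$, $\one_F=P_F\one$, $W_F=W\cap\R^F$. Define
$$
\sigma_i=\langle u_i,\one_J\rangle,\qquad w_i=P_Fu_i+\frac{\sigma_i}f\one_F=y_i+\frac1f\one_F ,
$$
where $y_i$ is the orthogonal projection of $u_i$ to $W_F$. For $R>0$ and $z\in\R^F$, let $\bar z=\langle z,\one_F\rangle/f$ and $\zeta_i=\langle z,w_i\rangle-R\sigma_i$. Finally, put
$$
\Omega=\{z\in\R^F:z_a>\bar z-R\text{ for }a\in F\},\qquad
I_J=\int_\Omega\det\Big(\sum_ic_iT'(\zeta_i)\,w_i\otimes w_i\Big)e^{-\sum_ic_iT(\zeta_i)}\,dz .
$$

\begin{lemma}\label{average}
For every $R>0$, we have $V_j(Q)/V_j(\Sigma)\ge\E_JI_J$.
\end{lemma}

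\begin{proof}
Let $\psi'=T$ and $\varphi(y)=\sum_ic_i\psi(\langle y,u_i\rangle)$ for $y\in\R^m$. For $t>0$ and $y\in W$, set
$$
\Phi_t(y)=\min_{s\in\R}\big(\varphi(y+s\one)-ts\big).
$$
As $T$ is an increasing bijection from $\R$ onto $(0,\infty)$, the minimum is attained at the unique $s$ with $\langle\nabla\varphi(y+s\one),\one\rangle=t$. For this $s$, the point $\nabla\varphi(y+s\one)$ lies in $tQ$, and its projection to $W$ is $\nabla\Phi_t(y)$. The function $\Phi_t$ is smooth. Its Hessian is a Schur complement of that of $\varphi$, hence positive definite.

We apply Lemma~\ref{faces} in $W$ to $\Phi_t$ and to the homothet
$$
D=\{y\in W:y_a\ge-Rf/m\text{ for all }a\}
$$
of $\Sigma$. Its $j$-faces $D_F=\{y\in D:y_a=-Rf/m\text{ for }a\in J\}$ are parallel to $W_F$ and have a common external angle $\alpha$. The set $\relint D_F+\R\one$ consists of the points $y=z+(\bar z-R)\one_J$ with $z\in\Omega$, and there $\langle y,u_i\rangle=\zeta_i$.

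The map $\Psi(z)=\sum_ic_iT(\zeta_i)w_i$ is the gradient of a strictly convex function on $\R^F$, so it is injective. Moreover, $\Psi(z)$ and $\nabla\varphi(y)$ have the same projection to $W_F$ and the same coordinate sum $\sum_ic_iT(\zeta_i)$. Let $X_{F,t}$ be the slice of $\Psi(\Omega)$ on which the coordinate sum is $t$. Lemma~\ref{faces} then reads
$$
t^jV_j(Q)\ge\alpha\sum_F\vol_j(X_{F,t}).
$$
Integration against $e^{-t}\,dt$ gives $j!\,V_j(Q)\ge\alpha\sqrt f\sum_JI_J$. On the other hand, $j!\,V_j(\Sigma)=\alpha\sqrt f\binom mk$.
\end{proof}

\section{The gain and the loss on a random face}\label{secmain}

The following estimate is the main step towards Theorem~\ref{main}.

\begin{prop}\label{global}
There is an absolute constant $\gamma_1>0$ such that, if $k\ge1$ and $k\log m\le\gamma_1m$, then
$$
\log\frac{V_j(Q)}{V_j(\Sigma)}\ge\gamma_1\theta-Cm^{-38}.
$$
\end{prop}

\begin{proof}
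Let $p=k/m$ and $R=100\sqrt{\log m}$. By the choice of $\gamma_1$, we may assume that $p$ is small and $m$ is large. Given $J$, we split the indices into
$$
\cA=\{i:a(i)\in F\},\quad \cB=\{i:a(i)\in J,\ d_i>\tfrac1m\},\quad\cD=\{i:a(i)\in J,\ d_i\le\tfrac1m\}.
$$
Put $\tau_i=\langle\delta_i,\one_J\rangle$, so that $\sigma_i=\tau_i$ on $\cA$ and $\sigma_i=1+\tau_i$ on $\cB\cup\cD$. All losses will be bounded in terms of
$$
\lambda=\sum_ic_i\big(\tau_i^2+\|P_J\delta_i\|^2\big)+\sum_{i\in\cB\cup\cD}c_id_i .
$$
Since $\delta_i\perp\one$, we have $\E_J\tau_i^2=p\frac{m-k}{m-1}d_i$. Therefore Lemma~\ref{basis} gives
\begin{equation}\label{lambda}
\E_J\lambda\le3p\,\varepsilon\le Cp\,\theta .
\end{equation}
Until the last step, $J$ is fixed.

\medskip\noindent{\bf Step 1: Restoring isotropy.}
Let $M=\sum_{i\notin\cD}c_i\,w_i\otimes w_i$, acting on $\R^F$. By \eqref{iso}, with respect to the splitting $W_F\oplus\R\one_F$,
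$$
M-\Id=\begin{pmatrix}-H&-x/\sqrt f\\-x^{*}/\sqrt f&(k-c(\cD))/f\end{pmatrix},\qquad H=\sum_{i\in\cD}c_i\,y_i\otimes y_i,\quad x=\sum_{i\in\cD}c_iy_i .
$$
For $i\in\cB\cup\cD$ we have $\|y_i\|^2\le\|P_Fu_i\|^2\le d_i$. As $\sum_ic_i\|P_Ju_i\|^2=k$, this gives $c(\cD)\le2k$. It follows that $\tr H\le\min\{\lambda,2p\}$ and $\|x\|^2\le2k\tr H$. In addition, $|k-c(\cD)|\le k$ and
$$
k-c(\cD)=\sum_{i\notin\cD}c_i\|P_Ju_i\|^2-\sum_{i\in\cD}c_i\|P_Fu_i\|^2\in[-\lambda,m\lambda].
$$
For small $p$ we conclude that $\|M-\Id\|_{HS}^2\le\min\{\lambda,\frac14\}$ and $\tr(M-\Id)\ge-2\lambda$. Hence
\begin{equation}\label{detM}
\log\det M\ge-3\lambda .
\end{equation}

Put $\hat w_i=M^{-1/2}w_i$ and $\ell_i=\|\hat w_i\|^2$ for all $i$. From $\|w_i\|^2\le\|P_Fu_i\|^2+1/f$ we get $\ell_i\le4$ for all $i$, and $\ell_i\le6d_i$ on $\cB$. On $\cA$ we have $\|w_i-u_i\|^2=\|P_J\delta_i\|^2+\tau_i^2/f$, while $\sum_{i\notin\cD}c_i\|\hat w_i-w_i\|^2=\|\Id-M^{1/2}\|_{HS}^2\le\lambda$. Moreover, $\sum_{i\notin\cD}c_i\ell_i=f$ and $c(\cA)\le f+\lambda$. Therefore
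\begin{equation}\label{close}
\sum_{i\in\cA}c_i\|\hat w_i-u_i\|^2\le4\lambda,\qquad\sum_{i\in\cA}c_i(\ell_i-1)\ge-7\lambda .
\end{equation}

\medskip\noindent{\bf Step 2: Jensen's inequality.}
Let $G$ be a standard Gaussian vector in $\R^m$, and take $z=M^{-1/2}P_FG$. Then $\zeta_i=\langle G,\hat w_i\rangle-R\sigma_i$ has mean $-R\sigma_i$ and variance $\ell_i$. We omit the terms $i\in\cD$ from the determinant in $I_J$, apply Lemma~\ref{BB} to the vectors $\sqrt{c_i}\,\hat w_i$, $i\notin\cD$, and divide by the density of $z$. This gives $I_J\ge\E[e^Y;z\in\Omega]$, where
\begin{align*}
Y&=\tfrac12\log\det M+\tfrac f2\log2\pi+\tfrac12\|P_FG\|^2+\sum_{i\notin\cD}c_i\ell_i\log T'(\zeta_i)-\sum_ic_iT(\zeta_i)+\tfrac14\cG,\\
\cG&=\sum_{i,l\in\cA}c_ic_l\langle\hat w_i,\hat w_l\rangle^2\big(\Xi(\zeta_i)-\Xi(\zeta_l)\big)^2\le f .
\end{align*}
By \eqref{Tbounds} and $\sum_ic_i\sigma_i^2=k$, we have $(\E Y^2)^{1/2}\le CmR^2$. Each $z_a-\bar z$ is centered with variance at most $2$, so $\Prob(z\notin\Omega)\le me^{-R^2/4}$. The inequalities of Jensen and Cauchy--Schwarz now yield
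\begin{equation}\label{jensen}
\log I_J\ge\log\Prob(z\in\Omega)+\E[Y\mid z\in\Omega]\ge\E Y-Cm^{-38}.
\end{equation}
Using $\log T'=T+\log g$ and $\sum_{i\notin\cD}c_i\ell_i=f$, we find
\begin{equation}\label{EY}
\E Y=\tfrac12\log\det M+\sum_ic_i\Theta_i+\tfrac14\E\cG,
\end{equation}
where $\Theta_i=-\E T(\zeta_i)$ on $\cD$, and
$$
\Theta_i=\tfrac12\ell_i\big(1-\ell_i-R^2\sigma_i^2\big)+(\ell_i-1)\,\E T(\zeta_i)\qquad\text{on }\cA\cup\cB .
$$

\medskip\noindent{\bf Step 3: The loss.}
For $i\in\cA$, put $G_i=\langle G,u_i\rangle$ and
$$
r_i=\E(\zeta_i-G_i)^2=\|\hat w_i-u_i\|^2+R^2\tau_i^2 .
$$
By \eqref{close}, $\sum_\cA c_ir_i\le5R^2\lambda$. We have $|\ell_i-1|\le3\min\{\sqrt{r_i},1\}$. Since $\E T(G_i)=1$ and $0<T''<1$, we also have $|\E T(\zeta_i)-1|\le C(\sqrt{r_i}+r_i)$. Hence $\Theta_i\ge\frac12(\ell_i-1)-Cr_i$ on $\cA$.

For $i\in\cB$, the bound $\ell_i\le\min\{4,6d_i\}$ gives $\Theta_i\ge-CR^2(d_i+\tau_i^2)-\E T(\zeta_i)$.

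It remains to bound $\E T(\zeta_i)$ on $\cB\cup\cD$. If $\tau_i<-\frac12$, then $\E T(\zeta_i)\le CR^2\tau_i^2$ by \eqref{Tbounds}. If $\tau_i\ge-\frac12$, then $\zeta_i\le-R/2+2|X|$ for a standard Gaussian variable $X$, and so
$$
\E T(\zeta_i)\le T(-R/4)+\E\big[T(2|X|);|X|>R/8\big]\le Ce^{-R^2/256}\le Cm^{-39}.
$$
Summing over $i$ and using \eqref{close}, we obtain
\begin{equation}\label{loss}
\sum_ic_i\Theta_i\ge-CR^2\lambda-Cm^{-38}.
\end{equation}

\medskip\noindent{\bf Step 4: The gain.}
We apply Lemma~\ref{robust} with $\xi_i=\Xi(\zeta_i)$ and $\xi_i'=\Xi(G_i)$. As $\Xi$ is $1$-Lipschitz, \eqref{hermite} shows that
\begin{equation}\label{gain}
\E\cG\ge h_1^2\sum_{i,l\in\cA}c_ic_l\rho_{il}^2(1-\rho_{il})-CR^2\lambda .
\end{equation}
Any two given indices both belong to $\cA$ with probability at least $1-2p$. We insert \eqref{detM}, \eqref{loss} and \eqref{gain} into \eqref{EY} and \eqref{jensen}, and average over $J$. By \eqref{lambda},
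$$
\log\E_JI_J\ge\E_J\log I_J\ge\Big(\tfrac14h_1^2(1-2p)-CR^2p\Big)\theta-Cm^{-38}.
$$
Since $R^2p\le10^4\gamma_1$, the proposition follows from Lemma~\ref{average} if $\gamma_1$ is small enough.
\end{proof}

\section{The case of an almost regular simplex}\label{seclocal}

The additive error in Proposition~\ref{global} matters only when $\theta$ is very small. In that range $Q$ contains a simplex that falls short of $\Sigma$ by an amount of order $\theta$, while one further vertex adds an amount of order $\sqrt\theta$.

\begin{prop}\label{local}
If $m$ exceeds an absolute constant, $1\le k\le m/10$ and $\theta\le m^{-30}$, then $V_j(Q)\ge e^\theta V_j(\Sigma)$.
\end{prop}

\begin{proof}
For each $a$, we have $1=\sum_ic_i\langle u_i,e_a\rangle^2\le c(\{i:a(i)=a\})+\varepsilon$, so the indices with $a(i)=a$ have weight at least $\frac12$. Choose one of them with minimal $d_i$, and let $L$ be the linear map that sends each $e_a$ to the chosen $u_i$. Then $L\Sigma\subset Q$. The operator $E=L-\Id_m$ maps $\R^m$ into $W$, and
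$$
\|E\|_{HS}^2\le2\varepsilon\le Cm^{-30},\qquad\tr(E|_W)=\tr E=-\tfrac12\|E\|_{HS}^2\ge-\varepsilon .
$$
Let $L'$ be the inverse of the adjoint of $L|_W$. It maps the normal cones of $\Sigma$, taken in $W$, to those of $L\Sigma$.

\medskip\noindent{\bf Step 1: The simplex.}
Consider a $j$-face of $\Sigma$, parallel to $W_F$. Its normal cone spans the $k$-dimensional space $U_F=W\cap W_F^\perp$. Let $X_F$ be a standard Gaussian vector in $U_F$ conditioned to lie in this cone, so that $\E\|X_F\|^2=k$. Under $L$, the product of the volume and the external angle of the face is multiplied by
$$
{\rm Jac}(L|_{W_F})\,{\rm Jac}(L'|_{U_F})\,\E\exp\big(\tfrac12\|X_F\|^2-\tfrac12\|L'X_F\|^2\big).
$$
By Jensen's inequality and Taylor's formula, the logarithm of this factor is at least
$$
\tr(P_{W_F}E)-\tr(P_{U_F}E)+\E\langle EX_F,X_F\rangle-Cm\|E\|^2,
$$
where $P_{W_F},P_{U_F}$ are the orthogonal projections. By permutation symmetry, the averages over $F$ of $P_{W_F}$, $P_{U_F}$ and $\E\,X_F\otimes X_F$ are $j/n$, $k/n$ and $k/n$ times the projection onto $W$. Another application of Jensen's inequality gives
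\begin{equation}\label{simplex}
V_j(L\Sigma)\ge e^{-Cm\theta}\,V_j(\Sigma).
\end{equation}

\medskip\noindent{\bf Step 2: One more vertex.}
Fix an index $i$, and let $\beta=L^{-1}u_i$ and $\eta=\min_a\|\beta-e_a\|$. Then $\sum_a\beta_a=1$ and $\|\beta\|\le2$. We claim that
\begin{equation}\label{vertex}
V_j(Q)\ge\Big(1+\frac{\eta}{Cm^5}\Big)V_j(L\Sigma).
\end{equation}

For a polytope $P$, let $\mu_P$ be its area measure of order $j-1$, normalized to be a probability measure on the unit sphere of $W$. It is proportional to the sum, over the $(j-1)$-faces of $P$, of the volume of the face times the $k$-dimensional Hausdorff measure on the unit vectors of its normal cone. The support function of $L\Sigma$ is at most $1$ on the sphere. Hence the monotonicity of mixed volumes gives
$$
\frac{V_j(Q)}{V_j(L\Sigma)}-1\ge\int(h_Q-h_{L\Sigma})\,d\mu_{L\Sigma}\ge\frac12\int\big(\langle\beta,\nu\rangle-h_\Sigma(\nu)\big)_+\,d\mu_\Sigma(\nu).
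$$
For the second inequality we substituted $L'\nu/\|L'\nu\|$ for the normal. This changes all volumes and Hausdorff measures involved by factors $1+O(m\|E\|)$, and $\langle u_i-Le_a,L'\nu\rangle=\langle\beta-e_a,\nu\rangle$.

Under $\mu_\Sigma$, the vector $\nu$ is normal to the face omitting a uniformly random set $J$ of $r=k+1$ vertices. The numbers $x_a=h_\Sigma(\nu)-\nu_a$ are non-negative and vanish outside $J$, and
$$
\langle\beta,\nu\rangle-h_\Sigma(\nu)=-\sum_{a\in J}\beta_ax_a .
$$
As $-\nu$ is the projection of $x$ to $W$, we have $\sum_ax_a\ge1$. Given $J$, the $x_a$ with $a\in J$ thus have a common mean of at least $1/m$. Put $\sigma=\sum_{a\in J}\beta_a$ and $q=\E\max\{-\sigma,0\}$. By Jensen's inequality, the last integral is at least $q/m$. So \eqref{vertex} follows once we show that $\eta\le Cm^4q$.

A random $r$-subset of the complement of $J$ has the same distribution as $J$, and given $J$, the sum of $\beta$ over it has mean $r(1-\sigma)/(m-r)$. Therefore $\E(\sigma-1)_+\le mq$. Consider
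$$
Z=\sigma(1-\sigma)=\sum_{a\in J,\,a'\notin J}\beta_a\beta_{a'},\qquad\omega=1-\|\beta\|^2=\sum_{a\ne a'}\beta_a\beta_{a'} .
$$
Since $|\sigma|,|1-\sigma|\le2\sqrt m$, the negative part of $Z$ has mean at most $4m^{3/2}q$. Let $p_1=\frac{r(m-r)}{m(m-1)}\ge\frac1m$ and $p_2=\frac{r-1}{m-2}\,p_1\le\frac14p_1$. Then, for every $a$,
$$
\E Z=p_1\omega,\qquad\E[Z;a\in J]=(p_1-2p_2)\,\beta_a(1-\beta_a)+p_2\omega .
$$
The first identity gives $\E|Z|\le|\omega|+8m^{3/2}q$. The second then gives
$$
s:=\max_a|\beta_a(1-\beta_a)|\le Cm^3(q+|\omega|).
$$
Each $\beta_a$ is within $2s$ of $0$ or $1$. If $s<\frac1{2m}$, then exactly one of them is near $1$, and $\eta\le2s\sqrt m$. Otherwise $\eta\le3\le6ms$. Finally, $\|L\beta\|=\|Le_a\|=1$ implies
$$
\omega=\langle(L^*L-\Id_m)(\beta-e_a),\beta+e_a\rangle\qquad\text{for all }a,
$$
so $|\omega|\le9\|E\|\eta$. Altogether $\eta\le Cm^4(q+m^{-15}\eta)$. For large $m$ this gives $\eta\le Cm^4q$, and \eqref{vertex} is proved.

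\medskip\noindent{\bf Step 3: Choosing the vertex.}
Take $i$ so that $\eta$ is maximal. We claim that $\theta\le Cm^4\eta^2$. As $\theta\le1$, we may assume that $m\eta$ is below a small absolute constant. By \eqref{iso}, the matrix $(L^*L)^{-1}=\sum_lc_l\,L^{-1}u_l\otimes L^{-1}u_l$ is within $Cm\eta$ of a diagonal matrix in operator norm. Since $L^*L$ is close to the identity, the same holds for $L^*L$. Thus $|\langle Le_a,Le_{a'}\rangle|\le Cm\eta$ for $a\ne a'$. Every $u_l$ is within $2\eta$ of some $Le_a$, so each pair of indices satisfies $|\rho_{ll'}|\le Cm\eta$ or $1-\rho_{ll'}\le8\eta^2$. The claim follows.

Now \eqref{simplex} and \eqref{vertex} yield
$$
\frac{V_j(Q)}{V_j(\Sigma)}\ge e^{-Cm\theta}\Big(1+\frac{\sqrt\theta}{Cm^7}\Big).
$$
Since $\sqrt\theta\ge m^{15}\theta$, this is at least $e^\theta$ for large $m$.
\end{proof}

\section{Proof of Theorem~\ref{main} and of Theorem~\ref{surface}}

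\noindent{\bf Proof of Theorem~\ref{main} and of Theorem~\ref{surface} (i): }
If $\gamma$ is small, then the condition $1\le k\le\gamma n/\log n$ forces $m$ to be large and $k\log m/m$ to be small. We use Proposition~\ref{global} if $\theta>m^{-30}$, and Proposition~\ref{local} otherwise. In both cases $V_j(Q)\ge e^{\theta/C}V_j(\Sigma)$.

The basis of Lemma~\ref{basis} is the lift of the vertex set $X\subset S^{n-1}$ of a regular simplex, and
$$
\sum_ib_i\dist(v_i,X)^2\le\varepsilon\le C\theta .
$$
The asserted inequality now follows from \eqref{lift}. If $V_j(K)=V_j(\Delta_n)$, then $\{v_1,\dots,v_N\}=X$, and $K=\conv X$ because $V_j$ is strictly monotone on convex bodies. The case $k=1$ is Theorem~\ref{surface} (i). \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{surface} (ii): }
No lifting is needed here. We write $u_i,c_i$ for the data in \eqref{john}, so that $\pm u_i\in K$. We put $\rho_{il}=\langle u_i,u_l\rangle$ and redefine
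$$
\theta_i=\sum_lc_l\rho_{il}^2(1-\rho_{il}^2),\qquad\theta=\sum_ic_i\theta_i .
$$
Let $a$ be a random index with $\Prob(a=i)=c_i/n$, and let $K_a$ be the orthogonal projection of $K$ onto $u_a^\perp$. For unit vectors $\nu$ we have $\sum_ic_i|\langle\nu,u_i\rangle|\le\sqrt n$. So Cauchy's projection formula gives
\begin{equation}\label{cauchy}
\frac{(n-1)!}{2^n\sqrt n}\,S(K)\ge\E_aI_a,\qquad\text{where }I_a=\frac{(n-1)!}{2^{n-1}}\vol_{n-1}(K_a).
\end{equation}

Fix $a$. Let $\cD=\{i:\rho_{ai}^2>\frac34\}$, and let $\cA$ be its complement. Denote by $w_i$ the projection of $u_i$ to $u_a^\perp$, and put $M=\sum_\cA c_i\,w_i\otimes w_i$. On $u_a^\perp$, the operator $\Id-M$ is positive semidefinite, with trace
$$
\sum_{i\in\cD}c_i(1-\rho_{ai}^2)\le\min\{\tfrac13,\tfrac43\theta_a\}.
$$
Moreover, $\sum_\cA c_i\rho_{ai}^2\le4\theta_a$, and hence $c(\cD)\ge1-4\theta_a$. For $i\in\cA$ let $\hat w_i=M^{-1/2}w_i$ and $\ell_i=\|\hat w_i\|^2\in[\frac14,\frac32]$. Then
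\begin{equation}\label{symloss}
\log\det M\ge-2\theta_a,\qquad
\sum_{i\in\cA}c_i\ell_i\log\ell_i\ge\sum_{i\in\cA}c_i(\ell_i-1)=c(\cD)-1\ge-4\theta_a,
\end{equation}
and, as in \eqref{close}, $\sum_\cA c_i\|\hat w_i-u_i\|^2\le C\theta_a$.

Let $T_0$ be the odd function with $T_0'(y)=T'(|y|)$, so that $T_0'e^{-|T_0|}=2g$. For $y\in u_a^\perp$ put $\zeta_i=\langle y,\hat w_i\rangle/\sqrt{\ell_i}$ and
$$
\Psi(y)=\sum_{i\in\cA}c_i\ell_iT_0(\zeta_i)\hat w_i .
$$
This map is injective, with derivative $\sum_\cA c_it_i\,\hat w_i\otimes\hat w_i$, where $t_i=\sqrt{\ell_i}\,T_0'(\zeta_i)$. In the norm $\|\cdot\|_*$ whose unit ball is $M^{-1/2}K_a$, we have $\|\Psi(y)\|_*\le\sum_\cA c_i\ell_i|T_0(\zeta_i)|$. We substitute $x=\Psi(y)$ in
$$
(n-1)!\vol_{n-1}(M^{-1/2}K_a)=\int_{u_a^\perp}e^{-\|x\|_*}\,dx
$$
and apply Lemma~\ref{BB}. The product $\prod_\cA g(\zeta_i)^{c_i\ell_i}$ is the standard Gaussian density on $u_a^\perp$. So Jensen's inequality gives
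$$
\log I_a\ge\tfrac12\log\det M+\tfrac12\sum_{i\in\cA}c_i\ell_i\log\ell_i+\tfrac14\,\E\sum_{i,l\in\cA}c_ic_l\langle\hat w_i,\hat w_l\rangle^2\big(\xi(t_i)-\xi(t_l)\big)^2,
$$
where $y$ is the projection of a standard Gaussian vector $G$ in $\R^n$.

For $\xi_i'=\Xi(|\langle G,u_i\rangle|)$ we have $\E(\xi(t_i)-\xi_i')^2\le C\|\hat w_i-u_i\|^2$. Hence Lemma~\ref{robust}, \eqref{hermite} and \eqref{symloss} imply
$$
\log I_a\ge\tfrac14h_2^2\Big(\theta-2\sum_{i\in\cD}c_i\theta_i\Big)-C\theta_a .
$$
Now $\E_a\theta_a=\theta/n$, and $\Prob(i\in\cD)\le\frac4{3n}$ for each $i$. Therefore $\log\E_aI_a\ge(\frac14h_2^2-\frac Cn)\theta$. By \eqref{cauchy}, this proves the inequality for large $n$.

Equality forces $\theta=0$. Then the vectors $\pm u_i$ are the vertices of a regular cross-polytope, which has surface area $2^n\sqrt n/(n-1)!$ and hence coincides with $K$. \qed

\section{Proof of Theorem~\ref{half}}

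We return to the notation of Section~\ref{secsetup}, and write $\widetilde K$ for the lift of $K$. Let
$$
v=\frac{V(K)}{V(\Delta_n)}=\frac{n!}{\sqrt m}\vol_n(\widetilde K),\qquad\varrho=\frac{S(K)}{nV(K)} .
$$
As $K\subset B^n$, we have $\varrho\ge1$. By the Brunn--Minkowski inequality, $V(sK+tB^n)^{1/n}$ is concave in $t$. Hence
\begin{equation}\label{BM}
V(sK-tK)\le V(sK+tB^n)\le(s+\varrho t)^nV(K)\qquad\text{for }s,t\ge0 .
\end{equation}

Barthe's reverse Brascamp--Lieb inequality \cite{Bar98} says that, under \eqref{iso}, every integrable $\phi\ge0$ on $\R$ satisfies
$$
\int^*_{\R^m}\sup\Big\{\prod_i\phi(s_i)^{c_i}:y=\sum_ic_is_iu_i\Big\}\,dy\ge\Big(\int_\R\phi\Big)^m .
$$
For $x>0$, take $\phi(s)=e^{-s}$ for $s\ge0$ and $\phi(s)=e^{s/x}$ for $s<0$. If $y=\sum_ic_is_iu_i$, and $s,t$ are the $c_i$-weighted sums of the positive and negative parts of the $s_i$, then $y\in s\widetilde K-t\widetilde K$ and $s-t=\langle y,\one\rangle$. The product equals $e^{-(s-t)}e^{-(1+1/x)t}$. For fixed $s-t$, the sets $s\widetilde K-t\widetilde K$ increase with $t$. Slicing by the level sets of $\langle\cdot,\one\rangle$ and using \eqref{BM}, we obtain
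$$
(1+x)^m\le\frac{1+1/x}{\sqrt m}\int_0^\infty\!\!\int_0^\infty e^{-s-t/x}\vol_n(s\widetilde K-t\widetilde K)\,ds\,dt\le(1+x)\,v\sum_{r=0}^n(\varrho x)^r .
$$
Choose $x=\frac1{2\varrho}\le\frac12$. Then $\log(1+x)\ge0.8\,x$, so $0.4\,n/\varrho\le\log(2v)$. Since $S(\Delta_n)=n^2V(\Delta_n)$, we conclude that
$$
\frac{S(K)}{S(\Delta_n)}=\frac{v\varrho}n\ge0.2\,\frac{2v}{\log(2v)}\ge0.2\,e>\frac12 . \eqno\qed
$$

\end{document}
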